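\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
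\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bAut}{\overline{\mathrm{Aut}}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\title{The classifying space of the three-dimensional\\ bordism category and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h\cC_3$ be the ordinary category of closed oriented surfaces and diffeomorphism classes of bordisms between them. We determine the rational homotopy type of its classifying space. Besides the classes coming from $MTSO_3$ there is one class in degree $7$, and in degree $2w$ there is one class for each normalised cuspidal eigenform of weight $w$ for $SL_2(\Z)$.

The first part of the paper uses geometrisation to reduce the problem to bordisms with local torus actions. The second part shows that their contributions cancel, except for that of the three-torus, which is computed by the cohomology of $SL_3(\Z)$.
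\end{abstract}

\section{Introduction}

The oriented bordism category comes in two forms. The $\infty$-category $\cC_d$ has closed $(d-1)$-manifolds as objects, and its mapping spaces are the moduli spaces $B\Diff_\partial(W)$ of bordisms. Its homotopy category $h\cC_d$ retains only diffeomorphism classes, and is the domain of topological field theories in Atiyah's sense. Both classifying spaces are infinite loop spaces, and they govern the invertible field theories.

Galatius, Madsen, Tillmann and Weiss \cite{GMTW} proved that $B\cC_d\simeq\Omega^{\infty-1}MTSO_d$ for all $d$. The space $B(h\cC_d)$ has been determined only for $d\le2$. Steinebrunner \cite{Ste1} showed that
\[
B(h\cC_1)\simeq\Omega^{\infty-2}\,\mathrm{hofib}(MTSO_2\to H\Z).
\]
In \cite{Ste2} he completed work of Tillmann \cite{Til} by proving
\begin{equation}\label{eq:d2}
B(h\cC_2)\simeq S^1\times\tau_{\ge3}Q\Big(\bigvee\nolimits_{g\ge0}S^2\Big).
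\end{equation}
Both computations rely on the short list of manifolds in these dimensions. For $d\geq 3$ the paper \cite{Ste2} gives a reduction to bordisms with positive boundary. Pointing to Juh\'asz's presentation of $h\cC_3$ \cite{Juh}, it also records the expectation that no meaningful description exists.

We show that for $d=3$ there is a complete rational answer. Let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $SL_2(\Z)$.

\begin{theorem}\label{thm:A}
For $n\geq1$,
\[
\dim_\Q\ \pi_nB(h\cC_3)\otimes\Q=
\begin{cases}
1& n\equiv2 \pmod 4,\\
1& n=7,\\
s_{n/2}& n\equiv0\pmod 4,\\
0&\text{otherwise.}
\end{cases}
\]
The map $B\cC_3\to B(h\cC_3)$ is injective on rational homotopy groups, and its image consists of the groups in degrees $n\equiv2\pmod4$. Consequently $H^*(B(h\cC_3);\Q)$ is the free graded-commutative algebra on one generator in each of the degrees $2,6,10,\dots$, one generator in degree $7$, and $s_w$ generators in degree $2w$ for each $w$.
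\end{theorem}

Thus the first cusp form $\Delta$ appears in $\pi_{24}$, and the ranks are unbounded, which is not the case for $d\le2$. The theorem is rational: we do not determine the torsion, and we make no claim about $d\ge4$.

\subsection*{Graph manifolds and torus actions}

We study the fiber of $B\cC_3\to B(h\cC_3)$, which measures the diffeomorphisms that have been forgotten. Infinite diffeomorphism groups of $3$-manifolds are caused by spheres and tori. We remove the spheres by passing to a localisation $\cC_3^\irr$, in which composition is gluing followed by prime decomposition. Let $\cG\subset\cC_3^\irr$ be the subcategory of graph manifolds between unions of tori. Hyperbolic pieces and surfaces of higher genus then make no contribution:

\begin{theorem}\label{thm:B}
The following square is rationally a pushout of connective spectra:
\[
\begin{tikzcd}
B\cG\ar[r]\ar[d]&B\cC_3^\irr\ar[d]\\
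B(h\cG)\ar[r]&B(h\cC_3^\irr).
\end{tikzcd}
\]
\end{theorem}

A graph manifold is glued from pieces with circle actions along pieces with $T^2$-actions. This gives a square of bordism categories in which three corners are essentially one- or two-dimensional. Theorem \ref{thm:square} says that this square computes the fiber we want, up to a correction from closed manifolds with virtually solvable fundamental group.

The idea of isolating closed components in a fiber sequence is taken from \cite{Ste1}. Our treatment of spheres builds on the sphere systems of Hatcher \cite{Hat95} and of Boyd, Bregman and Steinebrunner \cite{BBS1,BBS2}. These authors construct the prime decomposition map on moduli spaces, and announce a related freeness theorem for the modular operad of connected sums. Applied to sums of copies of $S^1\times S^2$, Proposition \ref{prop:irr} is a rational relative of a stable homology computation announced by Hatcher. The local torus actions are those of Cheeger and Gromov \cite{CG}, and the reflection trick in Lemma \ref{lem:vol} is due to Thurston and Davis \cite{Dav}.

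\subsection*{The three-torus and $SL_3(\Z)$}

In dimension one the difference between $B\cC_1$ and $B(h\cC_1)$ is due to a single closed manifold, the circle. In dimension three this role is played by $T^3$. Let $\St$ be the Steinberg module of $SL_3(\Z)$.

\begin{theorem}\label{thm:C}
The fiber of the map of spectra underlying $B\cC_3\to B(h\cC_3)$ is rationally
\[
\bigoplus_{k\ge0\text{ even}}\Sigma^{2k+3}\,C_*\big(SL_3(\Z);\St\otimes\Sym^k\Q^3\big),
\]
and its map to $B\cC_3$ is rationally null.
\end{theorem}

Theorem \ref{thm:A} follows from this by Borel--Serre duality and the computation of the cohomology of $SL_3(\Z)$ by Bajpai, Harder, Horozov and Moya Giusti \cite{BHHM}. The absence of odd $k$ is not formal. It rests on the non-vanishing of $L(f,w-2)$ for eigenforms $f$ of weight $w$.

\subsection*{Outline}

Section \ref{sec:recall} collects the tools we need, and Section \ref{sec:actions} introduces the categories of bordisms with torus actions. Section \ref{sec:spheres} removes the spheres. Section \ref{sec:pushouts} proves Theorem \ref{thm:B} and establishes the torus action square. In the second part, Section \ref{sec:corners} computes three corners of this square, Section \ref{sec:small} cancels all closed manifolds other than $T^3$, and Section \ref{sec:T3} proves Theorems \ref{thm:C} and \ref{thm:A}.

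\part{The torus action square}

\section{Recollections on rigid categories and $3$-manifolds}\label{sec:recall}

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve the orientation. Categories are $\infty$-categories, and $\cC=\cC_3$. We write $C_*$ for rational chains and identify rational spectra with chain complexes. A map between these is null if and only if it is zero on homotopy groups.

\subsection{Rigid categories}

A \emph{rigid} category is a symmetric monoidal category $(\cA,\sqcup,\emptyset)$ in which every object has a dual. Functors and pushouts of rigid categories are understood to be symmetric monoidal. The classifying space $B\cA$ is then the infinite loop space of a connective spectrum.

\begin{defn}
Let $\bL\cA$ be the desuspension of the rationalisation of this spectrum, so that $\pi_n\bL\cA=\pi_{n+1}B\cA\otimes\Q$.
\end{defn}

The functor $\bL$ preserves pushouts and is unchanged by inverting morphisms. A family of closed manifolds, that is, a map $Y\to\cA(\emptyset,\emptyset)$, induces $C_*Y\to\bL\cA$. For the bordism category of a tangential structure $\theta$ we have $\pi_n\bL=H_n(MT\theta;\Q)$ for $n\ge-1$, by \cite{GMTW}.

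An \emph{$\cA$-module} is a functor from $\cA$ to rational chain complexes. We write $[x]=C_*\cA(x,-)$. Day convolution satisfies $[x]\otimes[y]=[x\sqcup y]$ and has unit $\one=[\emptyset]$. Left Kan extension $F_!$ along a functor $F$ is symmetric monoidal, with $F_![x]=[Fx]$. In particular $\colim_\cA$ is symmetric monoidal and sends $[x]$ to $\Q$.

\begin{lem}\label{lem:formal}
Let $P\colon\cA\to\cA'$ be an essentially surjective functor of rigid categories. Let $A=\cA'(\emptyset,P-)$, which is a commutative algebra in space-valued functors on $\cA$.
\begin{enumerate}
\item[(i)] If $\cA(\emptyset,x)\to A(x)$ is a rational homology equivalence for all $x$, then $\bL P$ is an equivalence.
\item[(ii)] For any functor $F\colon\cA\to\cB$ of rigid categories, the functor from $\cB$ to the pushout $\cB\otimes_\cA\cA'$ is essentially surjective, and its algebra is $F_!A$.
\item[(iii)] If $A$ is free on $\colim_{y\in Y}\cA(x_y,-)$ for a family of objects $x_y$ indexed by a space $Y$, then the cofiber of $\bL P$ is $C_*Y$.
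\end{enumerate}
\end{lem}
\begin{proof}
In (i), duality shows that $P$ is a rational equivalence on all mapping spaces. Hence restriction along $P$ is an equivalence of module categories, and it preserves the constant module, whose colimit is $C_*B\cA$.

In general, restriction of space-valued functors along $P$ is conservative, preserves colimits, and satisfies the projection formula because of rigidity. By the Barr--Beck theorem, functors on $\cA'$ are therefore $A$-modules, and $\cA'$ is recovered from the free modules on corepresentable functors. Part (ii) is base change for categories of modules. In (iii) it follows that extending a functor $F$ over $\cA'$ amounts to choosing a family of morphisms $\emptyset\to Fx_y$. So the spectrum of $\cA'$ is obtained from that of $\cA$ by coning off $\Sigma^\infty_+Y$.
\end{proof}

Suppose that a submonoid $\mathsf m\subset\cA(\emptyset,\emptyset)$ consists of the disjoint unions of connected closed manifolds from some class, and let $Y$ be the moduli space of these connected manifolds. Regard $\mathsf m$ as a category with one object, and let $\cA/\mathsf m$ be the pushout of $\cA$ along $\mathsf m\to*$. By (ii) its mapping spaces are the homotopy orbits of $\mathsf m$, so the effect is to \emph{delete} these components from all bordisms. Since $\mathsf m$ is rationally free on $Y$, there is a cofiber sequence
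\begin{equation}\label{eq:red}
C_*Y\longrightarrow\bL\cA\longrightarrow\bL(\cA/\mathsf m).
\end{equation}
This is a rational form of the reduction fiber sequence of \cite{Ste1}. It also applies to homotopy categories, where $Y$ is a set.

Finally, for a map of modules $X\to\one$ we let $\one\hq X$ be the cofiber of the augmentation $\|X^{\otimes\bullet+1}\|\to\one$ of the associated semisimplicial module. All filtrations below come from unions of path components of mapping spaces, so they raise no questions of coherence.

\subsection{Diffeomorphisms of irreducible $3$-manifolds}

We use geometrisation and the following results.

\begin{fact}\label{fact:3mfd}
Let $W$ be a connected irreducible $3$-manifold.
\begin{enumerate}
\item[(a)] There is a minimal system of incompressible tori that cuts $W$ into Seifert fibered and atoroidal pieces, the \emph{JSJ pieces}. It is unique up to isotopy, even if $\partial W$ is compressible \cite[Theorem 1.9]{Hat07}. Unless $W$ is a torus bundle, the space of systems isotopic to it is contractible \cite{Hat76,Iva}; see also \cite{BBS1}.
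\item[(b)] Suppose that $W$ is Seifert fibered over an orbifold with $\chi<0$, or is a closed Nil-manifold. Then the fibration is unique up to isotopy, and the inclusion of the fiber-preserving diffeomorphisms into $\Diff(W)$ is an equivalence \cite{HKMR,MS,BK3}.
\item[(c)] If $W$ is spherical, or its interior is hyperbolic of finite volume, then $\Diff(W)$ is equivalent to the isometry group. If $W$ is closed and flat, it is equivalent to the group of affine automorphisms. If $W$ is a closed Sol-manifold, it is equivalent to a finite group \cite{Wal,Hat76,Iva,Hat83,Gab,BK1,BK2}.
\end{enumerate}
\end{fact}

\section{Bordisms with torus actions}\label{sec:actions}

Let $V=D^2\times S^1$. Let $K$ be the twisted interval bundle over the Klein bottle,
\[
K=(T^2\times[-1,1])/\big((x,y,t)\sim(x+\tfrac12,-y,-t)\big).
\]
We call $T^2\times I$, $V$ and $K$ the \emph{elementary} manifolds.

\begin{defn}
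An \emph{$\cS$-structure} on a surface or $3$-manifold is a locally defined effective circle action that is well-defined up to inversion. Fixed points are allowed. A \emph{$\cT$-structure} is a locally defined $T^2$-action, well-defined up to $GL_2(\Z)$, which near each orbit is modelled on an elementary manifold (on $T^2$ in the case of a surface). An \emph{$\cF$-structure} is a $\cT$-structure together with a locally constant choice of circle subgroup, called the \emph{fiber}.
\end{defn}

We write $\cS$, $\cT$ and $\cF$ for the corresponding rigid bordism categories. Their mapping spaces are $\coprod_W B\Aut_\partial(W)$, where $\Aut$ denotes the diffeomorphisms that preserve the structure. Their objects are unions of tori, together with spheres in the case of $\cS$. Forgetting structure gives a square
\begin{equation}\label{eq:square}
\begin{tikzcd}
\cF\ar[r]\ar[d]&\cS\ar[d]\\
\cT\ar[r]&\cC .
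\end{tikzcd}
\end{equation}

The orbit space of an $\cS$-manifold $W$ is a $2$-orbifold with cone points. Its boundary consists of the fixed set and the orbit space of $\partial W$. If there are no fixed points, then $W$ is a Seifert fiber space.

The solid torus has the $\cF$-structure $V_\infty$, whose fiber is the meridian, and the Seifert fibered structures $V_\alpha$ for $\alpha\in\Q/\Z$. The action on $V_0$ is free. The manifold $K$ has two $\cF$-structures, $K_x$ and $K_y$, fibered over $D^2(2,2)$ and over the M\"obius band respectively. We put $\Lambda_\alpha=V_\alpha\cup V_\infty$. This is a lens space, and we call $\Lambda_0$ the \emph{standard} $S^3$.

Let $\Gamma=GL_2(\Z)$, let $\Gamma_\infty$ be its upper triangular subgroup, and let $\Gamma_\infty^+=\Gamma_\infty\cap SL_2(\Z)$. In each of the structured categories in which they occur, we have
\begin{gather*}
\Aut V\simeq\Aut V_\infty\simeq T^2\rtimes\Gamma_\infty^+,\qquad
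\Aut V_\alpha\simeq\Aut\Lambda_\alpha\simeq T^2\rtimes\{\pm1\},\\
\Aut K\simeq\Aut K_x\simeq\Aut K_y\simeq O(2)\times\Z/2 .
\end{gather*}
Relative to the boundary, the automorphism groups of $V$, $T^2\times I$ and $K$ are equivalent to $1$, $\Z^2$ and $\Z$, in all four categories. A structure on one of these manifolds is determined, up to isomorphism relative to the boundary, by its restriction to the boundary. Hence:
\begin{equation}\label{eq:elem}
\parbox{.85\linewidth}{On unions of elementary manifolds, the functors in \eqref{eq:square} induce inclusions of path components of mapping spaces. For $\cF\to\cS$ and $\cT\to\cC$ they induce equivalences.}
\end{equation}

\begin{defn}
Let $\overline\cT$ be the bordism category of orbit spaces of $\cT$-manifolds. A morphism is a compact $1$-manifold with a local system of rank two lattices and an orientation of the total space. Each free endpoint is labelled by a slope (for $V$) or by an ordered pair of slopes spanning the lattice (for $K$). Define $\overline\cF$ in the same way, with a fiber slope in addition. We write $\bAut$ for automorphism groups in these categories.
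\end{defn}

The functors $\cT\to\overline\cT$ and $\cF\to\overline\cF$ induce equivalences of homotopy categories. A morphism of $\overline\cT$ or $\overline\cF$ without closed components has no automorphisms up to homotopy.

\section{Removing spheres}\label{sec:spheres}

Let $\cA$ be $\cC$ or $\cS$. In the case of $\cS$, all spheres and balls are required to be invariant. Spheres then correspond to arcs in the orbit space that end on the fixed set, and balls correspond to half-discs without cone points. A sphere is \emph{essential} if it does not bound a ball, and an $\cA$-manifold is \emph{irreducible} if it has no essential sphere. By inspection of orbit spaces, the connected irreducible $\cS$-manifolds without boundary spheres are the Seifert fiber spaces, $V_\infty$ and the $\Lambda_\alpha$.

Let $\Sph_p(W)$ be the space of ordered $(p+1)$-tuples of disjoint parametrised essential spheres in the interior of $W$. The next lemma is a variant of results in \cite{Hat95,BBS1}.

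\begin{lem}\label{lem:sph}
If $W$ contains an essential sphere, then $\|\Sph_\bullet(W)\|$ is contractible.
\end{lem}
\begin{proof}
Consider first the flag complex on the set of parametrised essential spheres, with adjacency given by disjointness. Given a simplicial map to it from a finite complex, choose an essential sphere $S$ transverse to all vertices in the image. Among the discs in $S$ that are bounded by a circle of intersection with one of these vertices, choose a minimal one $D$, belonging to the vertex $v$. By minimality, the interior of $D$ misses $v$, and $D$ misses all neighbours of $v$ in the image. Surgery on $v$ along $D$ gives two spheres, at least one of which is essential. It is disjoint from $v$ and from these neighbours, and it meets $S$ in fewer circles. So we may replace $v$ by it, and by induction the map is homotopic into the star of $S$.

Thus the flag complex is contractible. Its links are also contractible, since a finite subcomplex of the link of a simplex is coned off by a close parallel copy of a vertex of that simplex. By \cite[Proposition 2.14]{RWW}, the underlying semisimplicial set $\Sph^\delta_\bullet$ is contractible.

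Let $E_{p,q}\subset\Sph_p\times\Sph_q^\delta$ be the space of mutually disjoint tuples. Taking close parallel copies verifies the hypotheses of \cite[Theorem 6.2]{GRW14}, so $\|E_{\bullet,\bullet}\|\to\|\Sph_\bullet\|$ is a weak equivalence. Linear interpolation shows that it factors up to homotopy through $\|\Sph^\delta_\bullet\|$, as in \cite[Lemma 5.8]{GRW18}.
\end{proof}

\begin{defn}
Let $\cA_1$ be obtained from $\cA$ by deleting the components that are standard $3$-spheres. Let $\cA^\irr$ be the symmetric monoidal localisation of $\cA_1$ at $D^3\colon\emptyset\to S^2$.
\end{defn}

From now on we only consider objects of $\cA^\irr$ without sphere components. By \eqref{eq:red} there is a cofiber sequence
\begin{equation}\label{eq:S3}
C_*B\Aut(S^3)\longrightarrow\bL\cA\longrightarrow\bL\cA^\irr .
\end{equation}

\begin{prop}\label{prop:irr}
The map $\coprod_WB\Aut_\partial(W)\to\cA^\irr(\emptyset,M)$ is a rational homology equivalence. Here $W$ runs over the irreducible $\cA$-manifolds with boundary $M$ that have no standard $S^3$ as a component.
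\end{prop}
\begin{proof}
We work with $\cA_1$-modules. Capping off the incoming sphere gives $b\colon[S^2]\to\one$, and adding a ball component gives $i\colon\one\to[S^2]$. We have $bi\simeq\mathrm{id}$ because $S^3$ has been deleted. Hence $[S^2]\simeq\one\oplus X$ with $X=\fib(b)\simeq\cofib(i)$. This splitting is orthogonal for the self-duality of $S^2$, which therefore restricts to a perfect pairing $X\otimes X\to\one$.

Put $N=\one\hq(X\otimes X)$. A module inverts $D^3$ if and only if its tensor product with $X$ vanishes. This holds for $N$, since after tensoring with $X$ the coevaluation provides an extra degeneracy. The fiber of $\one\to N$ is a colimit of multiples of $X$, so it has no maps to such modules. Therefore $N\simeq C_*\cA^\irr(\emptyset,-)$.

The value of $X^{\otimes(2p+2)}$ at $M$ is the total fiber of the cube obtained from $C_*\cA_1(\sqcup^{2p+2}S^2,M)$ by capping off incoming spheres. These spheres come in $p+1$ pairs, and each face map glues one pair together. To a bordism in this cube we associate a manifold $W$, by gluing the remaining pairs and capping the unpaired spheres. We filter by the maximal number $\sigma(W)$ of disjoint, pairwise non-parallel essential spheres in $W$. The face maps and $i$ preserve $\sigma$. So does capping, except that capping one side of a pair that is essential in $W$ strictly lowers $\sigma$.

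Splitting off the images of $i$ identifies the total fiber, as a filtered complex, with the chains on those bordisms in which no incoming sphere bounds a ball component. By an innermost ball argument, this condition says that all $p+1$ spheres are essential in $W$. On the associated graded, the capping maps send these bordisms to the base point. So the associated graded of $N(M)$ is
\[
\bigoplus_W\cofib\Big(C_*\|\Sph_\bullet(W)\|_{h\Aut_\partial W}\longrightarrow C_*B\Aut_\partial W\Big).
\]
By Lemma \ref{lem:sph} only the terms with $\sigma(W)=0$ remain.
\end{proof}

In particular, the morphisms of $h\cA^\irr$ are classes of irreducible manifolds. They are composed by gluing, splitting along essential spheres, and discarding standard $3$-spheres.

\begin{prop}\label{prop:hirr}
There is a cofiber sequence $\Q\to\bL(h\cC)\to\bL(h\cC^\irr)$, whose first map is the class of $S^3$.
\end{prop}
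\begin{proof}
Let $\cO\subset h\cC$ be the subcategory whose objects are unions of spheres and whose connected morphisms are punctured copies of $\#^gS^1\times S^2$ with $g\ge0$. Replacing such a manifold by a surface of genus $g$ gives an equivalence $\cO\simeq h\cC_2$. By \eqref{eq:d2}, $\bL\cO\simeq\Q$ is generated by $S^3$. It remains to show that $h\cC\otimes_\cO*\to h\cC^\irr$ is a rational equivalence on mapping spaces.

By Lemma \ref{lem:formal}(ii), the space of maps $\emptyset\to M$ in the pushout is the homotopy colimit of the presheaf $h\cC(-,M)$ on $\cO$. This presheaf is a disjoint union indexed by the image $W\in h\cC^\irr(\emptyset,M)$. Suppose that $W$ has $n$ components, and remove a ball from each. By the Kneser--Milnor theorem, gluing identifies the summand of $W$ with the quotient of $\cO(-,\sqcup^nS^2)$ by the finite group that permutes diffeomorphic closed components of $W$. The colimit of this summand is therefore rationally a point.
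\end{proof}

\section{The two pushouts}\label{sec:pushouts}

A \emph{graph manifold} is an irreducible manifold all of whose JSJ pieces are Seifert fibered. Among irreducible manifolds with toral or empty boundary, these are the ones of simplicial volume zero. They form a rigid subcategory $\cG\subset\cC^\irr$, whose objects are the unions of tori.

\begin{defn}
A connected Seifert fiber space is \emph{large} if its base orbifold has $\chi<0$. The \emph{small} manifolds are the following connected closed manifolds:
\begin{itemize}
\item in $\cT$ and $\cF$, all of them;
\item in $\cS^\irr$, those that are not large Seifert fiber spaces;
\item in $\cG$ and $\cC^\irr$, those with virtually solvable fundamental group.
\end{itemize}
Deleting small components from these five categories gives $\cT^\circ$, $\cF^\circ$, $\cS^\circ$, $\cG^\circ$ and $\cC^\circ$.
\end{defn}

The forgetful functors send small manifolds to unions of small manifolds, so they descend to these quotients.

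\subsection{Caps}

Let $F\colon\cA\to\cB$ be one of the functors $\cG\to h\cG$, $\cF^\circ\to\cT^\circ$ and $h\cF^\circ\to h\cT^\circ$, and let $t$ be an object of $\cA$. Consider a morphism out of $t$ or $Ft$, and a component of it whose boundary is non-empty and lies in $t$. For the first functor we call this component a \emph{cap} if it is a solid torus. For the other two we call it a cap if it has an $\cF$-structure extending that of $t$. Composition never destroys a cap. Let $\Delta_\cA(t)$ and $\Delta_\cB(t)$ be the quotients of $[t]$ and $[Ft]$ by the submodules of morphisms that have a cap.

\begin{lem}\label{lem:caps}
The map $F_!\Delta_\cA(t)\to\Delta_\cB(t)$ is an equivalence.
\end{lem}
\begin{proof}
Filter $[t]$ and $[Ft]$ by the submodules of morphisms with at least $j$ caps. In both cases the $j$th graded piece is
\[
\bigoplus_{t=t_1\sqcup t_2}C_*\mathrm{Cap}_j(t_1)\otimes\Delta(t_2),
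\]
where $\mathrm{Cap}_j(t_1)$ is the space of morphisms $t_1\to\emptyset$ consisting of $j$ caps. These spaces are the same for $\cA$ and $\cB$. For the first functor this holds because $\Diff_\partial(V)$ is contractible, and for the others it follows from \eqref{eq:elem}. By induction on $|\pi_0t|$, the equivalence $F_![t]\simeq[Ft]$ is an equivalence on the graded pieces with $j>0$. So it is one for $j=0$ as well.
\end{proof}

\subsection{Hyperbolic pieces}

Fix a closed surface $M$, possibly empty, whose components have genus at least two. Let $W$ be irreducible with boundary $M\sqcup t$, where $t$ is a union of tori. Let $H(W)$ be the union of the JSJ pieces that are not Seifert fibered, pushed off $t$ and off each other. Then $\partial H=M\sqcup t_H$, where $t_H$ is a union of incompressible tori. Write $\Aut H=\Diff(H\text{ rel }M)$.

\begin{lem}\label{lem:vol}
The group $\Aut H$ is equivalent to a finite group. Moreover, there is a function $\nu(H)$ with values in a well-ordered set that has the following property. For $E\in\cG(t_H,t)$, we have $H(E\circ H)=H$ if $E$ has no cap, and $\nu(H(E\circ H))<\nu(H)$ otherwise.
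\end{lem}
\begin{proof}
Choose a flag triangulation of $M$ with no chordless $4$-cycle \cite{Dra}. Declare its $n$ dual $2$-cells to be mirrors meeting at right angles. This turns any $W$ with $M\subset\partial W$ into an orbifold, and reflecting gives a manifold cover $\widehat W$ with deck group $(\Z/2)^n$.

We claim that $\widehat H$ is hyperbolic of finite volume. For components of $H$ that miss $M$ this is geometrisation. For the other components we apply Thurston's hyperbolisation theorem for mirrored manifolds \cite{Ota}. A two-sided spherical or Euclidean suborbifold is a sphere, a torus, an annulus without corners, or a disc with at most four corners. The spheres and tori are inessential because $H$ is irreducible and atoroidal. The annuli are compressible because the mirrors are discs. By the choice of triangulation, the boundary of such a disc bounds a disc in $M$, and by irreducibility the suborbifold is then inessential. Finally, the orbifold is not Seifert fibered, because it has adjacent mirrors that are both hyperbolic polygons.

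The components of $\Aut H$ are contractible by \cite{Hat76,Iva} and Fact \ref{fact:3mfd}(c). There are finitely many of them, by Mostow rigidity and Waldhausen's theorem for manifolds with boundary patterns; this is Johannson's finiteness theorem \cite{Joh}.

Let $\nu(H)$ be the simplicial volume of $\widehat H$. These numbers are sums of normalised hyperbolic volumes, so they form a well-ordered set \cite[Chapter 6]{Thu}. If $E$ has no cap, then $t_H$ is incompressible in $E\cup H$, and the claim follows from the uniqueness of the JSJ decomposition.

Otherwise $\widehat{E\circ H}$ arises from a Dehn filling of $\widehat H$ by gluing graph manifolds along tori and splitting along spheres. The last two operations do not increase the simplicial volume, and the simplicial volume of the result is that of its hyperbolic pieces \cite{Som}. The Dehn filling strictly decreases it. Indeed, the filled manifold receives a degree one map from the orbifold filling along a large multiple of the same slopes, and this orbifold is hyperbolic of strictly smaller volume \cite{Thu}.
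\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $F\colon\cG\to h\cG$. Consider the $\cG$-module $N=C_*\cC^\irr(\emptyset,M\sqcup-)$ and the $h\cG$-module $N'=\Q[h\cC^\irr(\emptyset,M\sqcup-)]$. By Lemma \ref{lem:formal}(i), (ii) and duality, it suffices to show that $F_!N\to N'$ is an equivalence for every $M$.

By Lemma \ref{lem:vol} both modules are filtered by $\nu$. By Fact \ref{fact:3mfd}(a) and Proposition \ref{prop:irr}, their associated gradeds are
\[
\bigoplus_H\Delta_\cG(t_H)_{h\Aut H}\qquad\text{and}\qquad\bigoplus_H\Delta_{h\cG}(t_H)_{\Aut H}.
\]
The second sum involves strict orbits. These agree rationally with homotopy orbits because $\Aut H$ is equivalent to a finite group. So Lemma \ref{lem:caps} gives an equivalence on associated gradeds, and we conclude by transfinite induction.
\end{proof}

\subsection{Seifert pieces}

\begin{prop}\label{prop:seifert}
The following squares become pushouts after applying $\bL$:
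\[
\begin{tikzcd}
\cF^\circ\ar[r]\ar[d,"F"']&\cS^\circ\ar[d]&&h\cF^\circ\ar[r]\ar[d]&h\cS^\circ\ar[d]\\
\cT^\circ\ar[r]&\cG^\circ&&h\cT^\circ\ar[r]&h\cG^\circ .
\end{tikzcd}
\]
\end{prop}
\begin{proof}
We start with the left square. Let $N=C_*\cS^\circ(\emptyset,-)$, regarded as an $\cF^\circ$-module, and let $N'=C_*\cG^\circ(\emptyset,-)$, regarded as a $\cT^\circ$-module. By Lemma \ref{lem:formal} it suffices to show that $F_!N\to N'$ is an equivalence.

For $W$ in $\cS^\circ$, let $\Sigma(W)$ be the union of the large components. For $W$ in $\cG^\circ$, let it be the union of the large JSJ pieces. In both cases we push the pieces off the boundary and off each other, so that the complement is a union of elementary manifolds. Put
\[
\mu(\Sigma)=\big(-\chi(\text{base of }\Sigma),\ |\pi_0\partial\Sigma|\big).
\]
These pairs are well-ordered lexicographically, since each cone point contributes a number of the form $1-1/p$.

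Let $\Sigma$ be a union of large manifolds, and let $E$ be a morphism out of $\partial\Sigma$ in $\cF^\circ$ or $\cT^\circ$. If $E$ has no cap, then $\Sigma(E\circ\Sigma)=\Sigma$. In $\cG^\circ$ this is the characterisation of the JSJ decomposition by the condition that adjacent fibers do not match.

If $E$ has a cap, we absorb it into $\Sigma$. Absorbing a cylinder or a copy of $K$ preserves $\chi$ and lowers the number of boundary tori. Absorbing $V_\alpha$ lowers $-\chi$. Absorbing $V_\infty$ breaks the adjacent piece into solid tori and small manifolds. In each case we move any elementary pieces that arise into $E$, and we have then rewritten $E\circ\Sigma$ using a union of large manifolds with smaller $\mu$. By induction, $\mu(\Sigma(E\circ\Sigma))<\mu(\Sigma)$.

Thus $\mu$ filters $N$ and $N'$ compatibly. By Fact \ref{fact:3mfd}(a), (b) and \eqref{eq:elem}, the associated gradeds are
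\[
\bigoplus_\Sigma\Delta_{\cF^\circ}(\partial\Sigma)_{h\Aut\Sigma}\qquad\text{and}\qquad\bigoplus_\Sigma\Delta_{\cT^\circ}(\partial\Sigma)_{h\Aut\Sigma}.
\]
Lemma \ref{lem:caps} and transfinite induction finish the proof for the left square.

For the right square, replace $\Aut\Sigma$ by its image in $\pi_0\Aut(\partial\Sigma)$. The associated gradeds are now the strict orbits of this discrete group, so we must check that it acts with finite stabilisers. Suppose that an element fixes a morphism $E$ without caps and preserves each torus of $\partial\Sigma$. If $E$ joins such a torus to the outgoing boundary, the element acts trivially on it. Otherwise $E$ joins it to $K$ or to another torus of $\partial\Sigma$, without matching fibers. The element then preserves two distinct slopes, which leaves finitely many possibilities.
\end{proof}

\subsection{The square}

\begin{defn}
For $\cA=\cT,\cF$ let $R_\cA=\fib(\bL\cA\to\bL\overline\cA)$. For $\cA=\cS,\cC$ let
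\[
R_\cA=\fib\big(\bL\cA/\Q\to\bL(h\cA^\irr)\big),
\]
where $\Q$ is the class of the standard $S^3$. For a connected $\cA$-manifold $P$ put
\[
z(P)=\fib(C_*B\Aut P\to C_*B\bAut P),
\]
where $\bAut P=1$ for $\cA=\cS,\cC$. Let $Z_\cA=\bigoplus_Pz(P)$, where $P$ runs over the small $\cA$-manifolds and, for $\cA=\cS,\cC$, the standard $S^3$.
\end{defn}

The complexes $R_\cA$ form a square $R$ of the shape \eqref{eq:square}. By Proposition \ref{prop:hirr}, its last corner is the object of interest:
\[
R_\cC\simeq\fib\big(\bL\cC\to\bL(h\cC)\big).
\]
By \eqref{eq:red} and \eqref{eq:S3} there are cofiber sequences
\[
Z_\cA\longrightarrow R_\cA\longrightarrow\fib\big(\bL\cA^\circ\to\bL(h\cA^\circ)\big).
\]
These make the $Z_\cA$ into a square $Z$ that maps to $R$.

\begin{thm}\label{thm:square}
The map $Z\to R$ induces an equivalence on total cofibers.
\end{thm}
\begin{proof}
We need to show that the right-hand terms of these sequences form a pushout. The same manifolds are deleted from $\cG$ and from $\cC^\irr$, so by Theorem \ref{thm:B} we may replace $\cC^\circ$ by $\cG^\circ$. Now apply Proposition \ref{prop:seifert}.
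\end{proof}

\part{Computing the square}

\section{The three structured corners}\label{sec:corners}

\subsection{Circle actions}

\begin{prop}\label{prop:S}
The map $\bigoplus_{\alpha\in\Q/\Z}z(\Lambda_\alpha)\to R_\cS$ is an equivalence. In particular, $\pi_*R_\cS$ is concentrated in positive even degrees, and there it agrees with $\pi_*\bL\cS$.
\end{prop}
\begin{proof}
Let $\cA$ be obtained from $\cS^\irr$ or from $h\cS^\irr$ by deleting all $\Lambda_\alpha$. By \eqref{eq:red} and \eqref{eq:S3} it suffices to show that $B\cA$ is rationally acyclic.

Let $T=\partial V_0$. Filling the incoming torus with $V_0$ or with $V_\infty$ gives two maps $a,b\colon[T]\to\one$. Adding a component $V_\infty$ gives a section $i$ of $b$, because $V_\infty\cup V_\infty$ splits into a standard $S^3$. Let $X=\fib(b)\simeq\cofib(i)$, mapping to $\one$ by $a$, and let $N=\one\hq X$. We have $\colim X=0$. Hence $\colim N\simeq\Q$, and the augmentation from $\one$ to the constant module $\underline\Q$ extends over $N$. We will show that $N\simeq\underline\Q$, which gives $C_*B\cA\simeq\Q$.

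We argue as in Proposition \ref{prop:irr}. To a bordism with incoming tori, associate the manifold $W$ obtained by filling them with $V_0$. Filter by the number of components of $W$ without fixed points. The maps $a$ and $i$ preserve this number. The map $b$ lowers it, unless it is applied to a component $V_\infty$. So the associated graded of $N(t)$ is a sum over $W$ of augmented semisimplicial complexes. A $p$-simplex is an ordered $(p+1)$-tuple of distinct regular fibers, with parametrised neighbourhoods, in the components of $W$ without fixed points.

Suppose that $W$ has such a component. The semisimplicial space of these tuples is contractible by \cite[Theorem 6.2]{GRW14}, since a new fiber can always be added. For $\cS^\irr$ we take its homotopy orbits under $\Aut_\partial W$, so the term of $W$ vanishes. For $h\cS^\irr$ we obtain instead the quotient of $J^{\bullet+1}$ by $\Aut_\partial W$, where $J$ is the finite non-empty set of isotopy classes of single parametrised fibers. This is rationally acyclic, so the term again vanishes.

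The only remaining $W$ is the union of copies of $V_\infty$ that bounds $t$. It contributes $\Q$.
\end{proof}

\begin{lem}\label{lem:vanish}
The following families induce the zero map from homology to $\pi_*\bL\cS$:
\begin{enumerate}
\item[(i)] the family $V_\infty\cup V_\infty=S^1\times S^2$ over $BT^2$;
\item[(ii)] any family of principal circle bundles over oriented $2$-tori.
\end{enumerate}
\end{lem}
\begin{proof}
Taking associated $S^2$-bundles defines a functor to $\cS$ from the oriented one-dimensional bordism category over $BS^1$. The family in (i) factors through this category. Its $\bL$ is $\Sigma^{-1}C_*BS^1$, which is concentrated in odd degrees, whereas $H_*(BT^2)$ is even.

The family in (ii) factors through the category of oriented surfaces with free boundary and a map to $BS^1$. This category maps to $\cS$ by forming the circle bundle and collapsing the circles over the free boundary. By Genauer \cite{Gen} its $\bL$ is $C_*(BSO(2)\times BS^1)$, and closed surfaces map to it through the map
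\[
MTSO_2\wedge BS^1_+\longrightarrow\Sigma^\infty_+(BSO(2)\times BS^1)
\]
given by the Euler class. The vertical Euler class of a torus bundle is rationally zero, because it is pulled back from $BSL_2(\Z)$.
\end{proof}

\subsection{Torus actions}

Write $\Sym^k_r=\Sym^k\Q^r$. For $\Gamma'\subset GL_r(\Z)$, the eigenspaces of multiplication by $2$ on $T^r$ give a natural splitting
\begin{equation}\label{eq:weights}
C_*B(T^r\rtimes\Gamma')\simeq\bigoplus_{k\ge0}\Sigma^{2k}C_*(\Gamma';\Sym^k_r).
\end{equation}

The bordisms in $\cT$ and $\cF$ whose components are torus bundles over $1$-manifolds form one-dimensional bordism categories with tangential structure. So do their images in $\overline\cT$ and $\overline\cF$. By \cite{GMTW}, their contributions to $R_\cT$ and $R_\cF$ are
\[
\tau=\bigoplus_{k>0}\Sigma^{2k-1}C_*(\Gamma;\Sym_2^k\otimes\det),\qquad
\tau'=\bigoplus_{k>0}\Sigma^{2k-1}C_*(\Gamma_\infty;\Sym^k_2\otimes\det).
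\]

\begin{fact}[Eichler--Shimura]\label{fact:ES}
For $k>0$, the homology groups of $\Gamma_\infty$ and $\Gamma$ with coefficients in $\Sym_2^k\otimes\det$ vanish except in degree $1$ for even $k$. In that case the map from the first to the second is injective. Its cokernel is a space of cuspidal modular symbols of weight $k+2$, in which every eigenform occurs once.
\end{fact}

Invariant tubular neighbourhoods of the singular orbits are unique up to contractible choice. So Lemma \ref{lem:formal}(iii) gives
\[
R_\cT/\tau\simeq z(V)\oplus z(K),\qquad
R_\cF/\tau'\simeq z(V_\infty)\oplus\bigoplus_{\alpha}z(V_\alpha)\oplus z(K_x)\oplus z(K_y).
\]
A family of closed manifolds maps to these quotients by summing over its singular orbits.

Let $\kappa$ be the square with $\kappa_\cF=z(K_x)\oplus z(K_y)$, $\kappa_\cT=z(K)$ and $\kappa_\cS=\kappa_\cC=0$. Let $R'$ be the fiber of the projection $R\to\kappa$. Then $R'_\cS=R_\cS$ and $R'_\cC=R_\cC$, while $R'_\cT$ and $R'_\cF$ come from the bordisms in which $K$ does not occur. Let $U$ be the pushout of $R'_\cT\leftarrow R'_\cF\to R_\cS$.

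\begin{prop}\label{prop:U}
The map $\tau\to U$ induces an isomorphism $\pi_*\tau/\pi_*\tau'\cong\pi_*U$.
\end{prop}
\begin{proof}
Let $r\to R'_\cF$ be the part built from $\tau'$ and $z(V_\infty)$. Since $z(V_\infty)\simeq z(V)$, the cofiber of $r\to R'_\cT$ is $\tau/\tau'$. The closed manifolds $\Lambda_\alpha$ give a splitting $R'_\cF\simeq r\oplus\bigoplus_\alpha z(\Lambda_\alpha)$. By Proposition \ref{prop:S}, the second summand maps to $R_\cS$ by an equivalence. In view of Fact \ref{fact:ES}, it remains to show that $\pi_*r\to\pi_*R_\cS$ is zero, and we only need to consider even degrees.

The attaching map $z(V_\infty)\to\Sigma\tau'$ records the boundary torus. On homotopy groups it is the map
\[
H_*(\Gamma_\infty^+;\Sym_2^k)\longrightarrow H_*(\Gamma_\infty;\Sym_2^k\otimes\det)
\]
for a subgroup of index two, so it is surjective. Therefore $\pi_{2k}r$ injects into $H_0(\Gamma^+_\infty;\Sym^k_2)$. This group is zero for odd $k$. For even $k$ the diagonal reflections act trivially on it, so the family of Lemma \ref{lem:vanish}(i) maps to it by twice the projection from $H_{2k}(BT^2)$. Thus $\pi_{2k}r$ is spanned by classes of this family, and these vanish in $R_\cS$.
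\end{proof}

\section{Small closed manifolds}\label{sec:small}

For a closed manifold $P$, let $Z(P)$ consist of the summands of $Z$ whose underlying manifold is $P$. If $P$ is irreducible, this is a subsquare, and its maps forget structure.

The reducible manifolds that occur are $S^1\times S^2$ and $\RP^3\#\RP^3$. A structure on one of these that becomes reducible in $\cS$ or in $\cC$ maps into the summands of $S^3$ and $\RP^3$. One sees this by repeating the construction of $Z$, deleting only $S^3$, $P$ and the prime summands of $P$. So $Z$ is filtered with graded pieces $Z(P)$, and in these pieces such maps are zero.

Call an $\cS$- or $\cT$-structure a \emph{leaf} if it has exactly one $\cF$-refinement with non-zero $z$, up to isomorphism, and the forgetful map on $z$ is an equivalence. Removing a leaf together with this refinement does not change the total cofiber. After removing some leaves, other structures may become leaves.

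\begin{lem}\label{lem:small}
If $P\ne T^3$ is irreducible, then the total cofiber of $Z(P)$ is zero.
\end{lem}
\begin{proof}
By the classification of Seifert fibrations and torus bundles \cite{Sco}, every structure on $P$ can be made compatible with the geometry of $P$. Its automorphism group is an extension of a group of diffeomorphisms of the orbit space by a group of vertical maps. In the spherical and flat cases, both of these retract onto their isometric or affine subgroups. We combine this with Fact \ref{fact:3mfd}.

\emph{Sol.} There are no $\cS$-structures. All groups involved are equivalent to finite groups, so all summands vanish.

\emph{Nil.} Each $\cT$-structure has a unique invariant slope, and so it is a leaf. The unique $\cS$-structure remains, and its $z$ maps to $Z_\cC(P)$ by an equivalence.

\emph{Flat.} The three kinds of structure correspond to the rational lines, planes and flags that are invariant under the holonomy. Their automorphism groups are equivalent to the stabilisers in the affine group of $P$. If the holonomy is $(\Z/2)^2$, all these groups are finite.

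Otherwise the holonomy is cyclic and non-trivial, with axis $\ell_0$ and invariant complement $\Pi_0$. The plane $\Pi_0$ gives a torus bundle whose monodromy does not have the eigenvalue $1$. For this structure and its refinements, the fiber of $B\Aut\to B\bAut$ therefore has finite homotopy groups, and $z=0$.

There are further structures only if the holonomy is $\Z/2$. They are the lines $\ell\subset\Pi_0$, the planes $\ell+\ell_0$, and the flags $\ell\subset\ell+\ell_0$ and $\ell_0\subset\ell+\ell_0$. For given $\ell$ these four have the same stabiliser, and their $\bAut$ is finite up to homotopy. So $\ell$ is a leaf, and after its removal $\ell+\ell_0$ is a leaf. Only $\ell_0$ remains, and its stabiliser is the whole affine group.

\emph{Spherical.} Write $P=S^3/\pi$. The moduli spaces of the three kinds of structure are the homotopy orbits of the isometry group of $P$ on the spaces of circles, $2$-tori and flags in $SO(4)$ that are normalised by $\pi$. Every $\bAut$ is finite up to homotopy, since it preserves a pair of distinct slopes.

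Let $\pi_l$ and $\pi_r$ be the images of $\pi$ under $SO(4)\to SO(3)\times SO(3)$, and let $X_l,X_r\subset\RP^2$ be their fixed sets. These parametrise the left and right Hopf circles normalised by $\pi$, and $X_l\times X_r$ parametrises the $2$-tori. By the classification of free actions \cite{Sco}, one of the two groups, say $\pi_r$, is cyclic of order different from $2$. So $X_r$ is a point or $\RP^2$, and in either case it is rationally acyclic.

A circle that is not a Hopf circle lies in a unique $2$-torus, so it is a leaf. A left Hopf circle is a leaf because the tori containing it form a copy of $X_r$. After removing these, each torus is a leaf, as it contains a unique right Hopf circle. What remains is the moduli space of right Hopf circles. Its map to $B\Diff(P)$ has fiber $X_r$ and is a rational equivalence.
\end{proof}

\begin{prop}\label{prop:T3}
The map $Z(T^3)\to R'$ induces an equivalence on total cofibers.
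\end{prop}
\begin{proof}
There are three $\cT$-structures on reducible manifolds:
\begin{itemize}
\item $P_1=V\cup V\cong S^1\times S^2$, in which the two meridians agree;
\item $P_2=V\cup K\cong S^1\times S^2$, with meridian $y$;
\item $P_3=V\cup K\cong\RP^3\#\RP^3$, with meridian $x$.
\end{itemize}
Each has one refinement whose fiber is the meridian. This refinement has the same $z$ as $P_j$, and it is reducible in $\cS$. The other refinements are Seifert fibrations.

On $\RP^3\#\RP^3$ there is one Seifert fibration, with base $\RP^2$. Its space of refinements is equivalent to $\RP^2$, and they all have type $P_3$. So it is a leaf, and after its removal $P_3$ is a leaf. Hence $Z(\RP^3\#\RP^3)$ has zero total cofiber. By Lemma \ref{lem:small} and Theorem \ref{thm:square}, the subsquare $Z'\subset Z$ belonging to $S^3$, $T^3$ and $S^1\times S^2$ has the same total cofiber as $R$.

The only structures in $Z'$ that involve $K$ are $P_2$ and its two refinements. They form a quotient square of $Z'$. This quotient maps to $\kappa$ by an equivalence, because the solid torus in $P_2$ is determined by $K$. So the subsquare $Z''\subset Z'$ of the remaining summands has the same total cofiber as $R'$.

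The Seifert fibrations of $S^1\times S^2$ have base $S^2(p,p)$ with $p\ge1$. The space of refinements of type $P_1$ of such a fibration is contractible for $p>1$, and is equivalent to $\RP^2$ for $p=1$. So these fibrations are leaves in $Z''$, and after their removal $P_1$ is a leaf. Since $Z(S^3)$ has zero total cofiber, only $Z(T^3)$ is left.
\end{proof}

\section{The three-torus}\label{sec:T3}

Let $G=SL_3(\Z)$. Let $G_1$, $G_2$ and $G_{12}$ be the stabilisers of a line, a plane and a flag in $\Q^3$. The manifold $T^3$ has one structure of each kind, with the following automorphism groups:
\[
\begin{array}{c|cccc}
&\cC&\cS&\cT&\cF\\\hline
\Aut&T^3\rtimes G&T^3\rtimes G_1&T^3\rtimes G_2&T^3\rtimes G_{12}\\
\bAut&1&1&S^1\rtimes\Gamma&S^1\rtimes\Gamma_\infty
\end{array}
\]
Here $\Gamma$ acts on $S^1$ through the determinant.

Reversing all orientations defines compatible involutions of all our categories. Every complex therefore splits into eigenspaces, which we mark by $\pm$. The involution acts on $\tau$ by $-1$, since it changes the sign of the Thom class. Hence $U^+=0$ by Proposition \ref{prop:U}. On $Z(T^3)$ it is conjugation by $-\mathrm{id}\in GL_3(\Z)$, which acts on the $k$th summand of \eqref{eq:weights} by $(-1)^k$.

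\subsection{The even part}

\begin{prop}\label{prop:plus}
$R_\cC^+\simeq\bigoplus_{k\text{ even}}\Sigma^{2k+2}C_*(G;\St\otimes\Sym_3^k)$.
\end{prop}
\begin{proof}
Since $U^+=0$, Proposition \ref{prop:T3} identifies $R_\cC^+$ with the total cofiber of $Z(T^3)^+$. The graph formed by $G/G_1\leftarrow G/G_{12}\to G/G_2$ is the Tits building, whose reduced homology is $\St$ in degree $1$. So the row $\Aut$ of the table gives the stated complex. The row $\bAut$ gives nothing, because $\det^k$ is trivial for even $k$, and both $\Gamma$ and $\Gamma_\infty$ are rationally acyclic.
\end{proof}

\begin{fact}\label{fact:SL3}
There are isomorphisms $H_i(G;\St\otimes\Sym^k_3)\cong H^{3-i}(G;\Sym^k_3)$ \cite{BS}. The cohomology $H^*(G;\Sym^k_3)$ is concentrated in a single degree. It has dimension
\begin{itemize}
\item $1$, in degree $0$, if $k=0$ \cite{Sou};
\item $s_{k+2}$, in degree $3$, if $k>0$ is even;
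\item $s_{k+3}+1$, in degree $2$, if $k$ is odd.
\end{itemize}
The last two cases are \cite[Theorem 16]{BHHM}. The Eisenstein cohomology computed there is the whole cohomology, because $\Sym_3^k$ is not self-dual for $k>0$.
\end{fact}

\subsection{The odd part}

Let $G_2$ be the stabiliser of $\Pi=\langle e_1,e_2\rangle$, and write $G_2=N\rtimes\Gamma$ with $N\cong\Z^2$. The Levi subgroup $\Gamma$ acts on $e_3$ by the determinant. The Koszul complex gives
\begin{equation}\label{eq:kostant}
H_q(N;\Sym^k_3)\cong
\begin{cases}
\det^k&q=0,\\
\Sym_2^{k+1}\otimes\det&q=1,\\
\Sym_2^k\otimes\det&q=2.
\end{cases}
\end{equation}
For $w\in\Pi$ and $p\in\Sym^k\Pi$, the cycle $(e_3\mapsto e_3+w)\otimes p$ corresponds to the product $wp$. If $k$ is odd, then $-\mathrm{id}\in\Gamma$ acts by $-1$ on the term with $q=2$, so that term has no homology for $\Gamma$ or $\Gamma_\infty$.

\begin{lem}\label{lem:minus}
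$R_\cC^-\simeq\bigoplus_{k\text{ odd}}\Sigma^{2k}C_*(G,G_1;\Sym_3^k)$.
\end{lem}
\begin{proof}
We abbreviate $Z_\cA(T^3)^-$ to $Z^-_\cA$. The terms with $q=0$ in \eqref{eq:kostant} make up the homology of $B\bAut$. So only the terms with $q=1$ contribute to $Z^-_\cT$ and $Z^-_\cF$.

The map from these complexes to $\tau$ and $\tau'$ is the Gysin map of the base circle, followed by the classifying map of the $T^2$-bundle. Fiberwise over $B\Gamma$, it sends the cycle $(e_3\mapsto e_3+w)\otimes p$ to $\pm wp\in H_{2k+2}(BT^2)$. Hence $Z_\cT^-\simeq\tau$ and $Z_\cF^-\simeq\tau'$.

Let $Y$ be the pushout of $Z_\cT^-\leftarrow Z_\cF^-\to Z_\cS^-$. By Fact \ref{fact:ES}, $\pi_*Y$ is an extension of $\pi_*\tau/\pi_*\tau'$ by $\pi_*Z_\cS^-$. The map $\pi_*Z_\cS^-\to\pi_*R_\cS$ is zero, by Lemma \ref{lem:vanish}(ii) applied to the double cover on which the fibers are oriented. So Proposition \ref{prop:U} shows that $Z_\cS^-\to Y\to U$ is a cofiber sequence. By Proposition \ref{prop:T3}, $R_\cC^-$ is the pushout of $Z_\cC^-\leftarrow Y\to U$. It is therefore the cofiber of $Z_\cS^-\to Z_\cC^-$.
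\end{proof}

The next statement belongs to the circle of ideas of Harder's Eisenstein cohomology \cite{Har}. We give a direct proof with modular symbols.

\begin{prop}\label{prop:hecke}
If $k$ is odd, then $H_*(G,G_1;\Sym^k_3)=0$.
\end{prop}
\begin{proof}
For a rational plane $\Pi'$, let $\St(\Pi')$ be the kernel of the augmentation on the $\Q$-span of its lines. It is spanned by the symbols $[a,b]=\langle b\rangle-\langle a\rangle$. The Tits building gives an exact sequence
\[
0\to\St\to\bigoplus_{\Pi'}\St(\Pi')\to\Q[\mathbb P^2(\Q)]\to\Q\to0 .
\]
So it suffices to show that the induced map
\[
\rho\colon H_*(G;\St\otimes\Sym_3^k)\longrightarrow H_*(G_2;\St(\Pi)\otimes\Sym_3^k)
\]
is an isomorphism. By \eqref{eq:kostant} and Fact \ref{fact:ES}, the target is concentrated in degree $1$. There it is a space $E$ with subspace and quotient
\[
E_{\rm cusp}=H_0(\Gamma;\St(\Pi)\otimes\Sym_2^{k+1}\otimes\det),\qquad
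E/E_{\rm cusp}=H_1(\Gamma;\St(\Pi)\otimes\det)\cong\Q .
\]
The last isomorphism is given by the map to $H_1(\Gamma_\infty;\det)$ induced by $\St(\Pi)\subset\Q[\mathbb P^1(\Q)]$. By Fact \ref{fact:SL3}, the source of $\rho$ is also concentrated in degree $1$ and has the same dimension $s_{k+3}+1$. We show that $\rho$ is surjective.

\emph{Step 1: a class in the image.} The formula
\[
[a,b]\longmapsto\big([a,b]+[b,e_3]-[a,e_3]\big)\otimes e_3^k
\]
defines a $\Gamma$-equivariant map $\St(\Pi)\otimes\det\to\St\otimes\Sym_3^k$. Let $\xi$ be the image of a generator of $H_1(\Gamma;\St(\Pi)\otimes\det)$. Then $\rho(\xi)=\xi_0+\xi_1$, where $\xi_0$ comes from the term $[a,b]$ and projects to a generator of $E/E_{\rm cusp}$.

The class $\xi_1$ comes from the other two terms, and so from a generator of $H_1(\Gamma_\infty;\det)$. It is thus a non-zero multiple of the cycle $u\otimes([e_1,e_3]\otimes e_3^k)$, where $u$ fixes $e_1$ and $e_3$ and sends $e_2$ to $e_2+e_1$. The element $u$ lies in the unipotent radical of the stabiliser of $\langle e_1,e_3\rangle$. Hence $\xi_1$ lies in $E_{\rm cusp}$, and it is a non-zero multiple of the modular symbol $[e_1,e_3]\otimes e_1e_3^k$.

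This symbol pairs with an eigenform $f$ of weight $k+3$ to give a non-zero multiple of $L(f,k+1)$. Such an $f$ has weight at least $12$, so $k+1$ lies in the region where the Euler product converges absolutely, and this value is not zero. Thus $\xi_1$ has a non-zero component in every Hecke eigenline of $E_{\rm cusp}\otimes\mathbb C$.

\emph{Step 2: Hecke operators.} The coefficient modules in the source and target of $\rho$ come from $GL_3(\Q)$-modules. So the image of $\rho$ is stable under the operators $T_\ell$ that sum over the sublattices of index $\ell$ in $L=\Z^3$. We let $\ell$ range over the odd primes.

Replacing $L$ by $L+\frac12(L\cap\Pi)$ defines an operator on $E$ that commutes with these $T_\ell$. It fixes $\xi_0$ and acts on $E_{\rm cusp}$ by $2^{k+1}$. Hence $E=E_{\rm cusp}\oplus\Q\xi_0$ as a Hecke module.

One sublattice of index $\ell$ contains $L\cap\Pi$. It contributes the factor $\ell$ on $H_1(N;\Sym^k_3)$ and the factor $\ell^{-k}$ on $H_0(N;\Sym^k_3)$. The other sublattices come in groups of $\ell$, one group for each sublattice of index $\ell$ in $L\cap\Pi$. They contribute $\ell$ times the corresponding operator for $\Gamma$. That operator has eigenvalue $\ell^{-k-1}a_\ell(f)$ on the line of a normalised eigenform $f$, and eigenvalue $\ell+1$ on $H_1(\Gamma;\St(\Pi)\otimes\det)$. So the eigenvalues of $\ell^kT_\ell$ are
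\[
a_\ell(f)+\ell^{k+1}\ \text{ on the line of }f,\qquad 1+\ell^{k+1}+\ell^{k+2}\ \text{ on }\xi_0 .
\]
These systems of eigenvalues are pairwise distinct, by strong multiplicity one and Hecke's bound $a_\ell(f)=O(\ell^{(k+3)/2})$. By Step 1, $\rho(\xi)$ has a non-zero component in each eigenline. It therefore generates $E$ as a Hecke module.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The fiber in question is $\Sigma R_\cC$. By Lemma \ref{lem:minus} and Proposition \ref{prop:hecke} we have $R_\cC^-=0$. So $R_\cC=R_\cC^+$, and this is given by Proposition \ref{prop:plus}.

Orientation reversal acts on $H^*(MTSO_3;\Q)=\Q[p_1]\cdot u_{-3}$ by fixing $p_1$ and negating the Thom class $u_{-3}$. Hence $(\bL\cC)^+=0$, and the map $R_\cC\to\bL\cC$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:C},
\[
\pi_nB(h\cC_3)\otimes\Q\cong\big(\pi_nB\cC_3\otimes\Q\big)\oplus\pi_{n-2}R_\cC .
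\]
The first summand is $H_{n-1}(MTSO_3;\Q)$, which is $\Q$ for $n\equiv2\pmod4$ and zero otherwise. By Proposition \ref{prop:plus} and Fact \ref{fact:SL3}, the term $k=0$ contributes $\Q$ to $\pi_5R_\cC$. Each even $k>0$ contributes a space of dimension $s_{k+2}$ to $\pi_{2k+2}R_\cC$. These contributions lie in the degrees $n=7$ and $n=2(k+2)$.

Finally, $B(h\cC_3)$ is a connected infinite loop space whose rational homotopy groups are finite-dimensional. Its rational cohomology is therefore free on the duals of these groups.
\end{proof}

\begin{thebibliography}{BHHM20}
\small
\bibitem[BHHM20]{BHHM} J.~Bajpai, G.~Harder, I.~Horozov and M.~Moya Giusti. Boundary and Eisenstein cohomology of $\mathrm{SL}_3(\Z)$. \emph{Math. Ann.} 377 (2020). arXiv:1812.03734.
\bibitem[BK19]{BK1} R.~Bamler and B.~Kleiner. Ricci flow and contractibility of spaces of metrics. arXiv:1909.08710.
\bibitem[BK23]{BK2} R.~Bamler and B.~Kleiner. Ricci flow and diffeomorphism groups of $3$-manifolds. \emph{J. Amer. Math. Soc.} 36 (2023).
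\bibitem[BK24]{BK3} R.~Bamler and B.~Kleiner. Diffeomorphism groups of prime $3$-manifolds. \emph{J. Reine Angew. Math.} 806 (2024).
\bibitem[BS73]{BS} A.~Borel and J.-P.~Serre. Corners and arithmetic groups. \emph{Comment. Math. Helv.} 48 (1973).
\bibitem[BBS24]{BBS1} R.~Boyd, C.~Bregman and J.~Steinebrunner. Moduli spaces of $3$-manifolds with boundary are finite. arXiv:2404.12748.
\bibitem[BBS26]{BBS2} R.~Boyd, C.~Bregman and J.~Steinebrunner. The prime decomposition fibre sequence for moduli spaces of reducible $3$-manifolds. arXiv:2604.02099.
\bibitem[CG86]{CG} J.~Cheeger and M.~Gromov. Collapsing Riemannian manifolds while keeping their curvature bounded I. \emph{J. Differential Geom.} 23 (1986).
\bibitem[Dav83]{Dav} M.~Davis. Groups generated by reflections and aspherical manifolds not covered by Euclidean space. \emph{Ann. of Math.} 117 (1983).
\bibitem[Dra99]{Dra} A.~Dranishnikov. Boundaries of Coxeter groups and simplicial complexes with given links. \emph{J. Pure Appl. Algebra} 137 (1999).
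\bibitem[Gab01]{Gab} D.~Gabai. The Smale conjecture for hyperbolic $3$-manifolds. \emph{J. Differential Geom.} 58 (2001).
\bibitem[GMTW09]{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann and M.~Weiss. The homotopy type of the cobordism category. \emph{Acta Math.} 202 (2009).
\bibitem[GRW14]{GRW14} S.~Galatius and O.~Randal-Williams. Stable moduli spaces of high-dimensional manifolds. \emph{Acta Math.} 212 (2014).
\bibitem[GRW18]{GRW18} S.~Galatius and O.~Randal-Williams. Homological stability for moduli spaces of high dimensional manifolds I. \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[Gen12]{Gen} J.~Genauer. Cobordism categories of manifolds with corners. \emph{Trans. Amer. Math. Soc.} 364 (2012).
\bibitem[Har90]{Har} G.~Harder. Some results on the Eisenstein cohomology of arithmetic subgroups of $GL_n$. In: Lecture Notes in Math. 1447, Springer, 1990.
\bibitem[Hat76]{Hat76} A.~Hatcher. Homeomorphisms of sufficiently large $P^2$-irreducible $3$-manifolds. \emph{Topology} 15 (1976).
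\bibitem[Hat83]{Hat83} A.~Hatcher. A proof of the Smale conjecture. \emph{Ann. of Math.} 117 (1983).
\bibitem[Hat95]{Hat95} A.~Hatcher. Homological stability for automorphism groups of free groups. \emph{Comment. Math. Helv.} 70 (1995).
\bibitem[Hat07]{Hat07} A.~Hatcher. \emph{Notes on basic $3$-manifold topology}. 2007.
\bibitem[HKMR12]{HKMR} S.~Hong, J.~Kalliongis, D.~McCullough and J.~H.~Rubinstein. \emph{Diffeomorphisms of elliptic $3$-manifolds}. Lecture Notes in Math. 2055, Springer, 2012.
\bibitem[Iva76]{Iva} N.~Ivanov. Groups of diffeomorphisms of Waldhausen manifolds. \emph{Zap. Nauchn. Sem. LOMI} 66 (1976).
\bibitem[Joh79]{Joh} K.~Johannson. \emph{Homotopy equivalences of $3$-manifolds with boundaries}. Lecture Notes in Math. 761, Springer, 1979.
\bibitem[Juh18]{Juh} A.~Juh\'asz. Defining and classifying TQFTs via surgery. \emph{Quantum Topol.} 9 (2018).
\bibitem[MS13]{MS} D.~McCullough and T.~Soma. The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold. \emph{J. Differential Geom.} 93 (2013).
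\bibitem[Ota98]{Ota} J.-P.~Otal. Thurston's hyperbolization of Haken manifolds. In: \emph{Surveys in Differential Geometry} III, 1998.
\bibitem[RWW17]{RWW} O.~Randal-Williams and N.~Wahl. Homological stability for automorphism groups. \emph{Adv. Math.} 318 (2017).
\bibitem[Sco83]{Sco} P.~Scott. The geometries of $3$-manifolds. \emph{Bull. London Math. Soc.} 15 (1983).
\bibitem[Som81]{Som} T.~Soma. The Gromov invariant of links. \emph{Invent. Math.} 64 (1981).
\bibitem[Sou78]{Sou} C.~Soul\'e. The cohomology of $SL_3(\Z)$. \emph{Topology} 17 (1978).
\bibitem[Ste20]{Ste1} J.~Steinebrunner. The classifying space of the one-dimensional bordism category and a cobordism model for TC of spaces. arXiv:2004.14902.
\bibitem[Ste21]{Ste2} J.~Steinebrunner. The surface category and tropical curves. arXiv:2111.14757.
\bibitem[Thu80]{Thu} W.~Thurston. \emph{The geometry and topology of three-manifolds}. Princeton lecture notes, 1980.
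\bibitem[Til96]{Til} U.~Tillmann. The classifying space of the $1+1$ dimensional cobordism category. \emph{J. Reine Angew. Math.} 479 (1996).
\bibitem[Wal68]{Wal} F.~Waldhausen. On irreducible $3$-manifolds which are sufficiently large. \emph{Ann. of Math.} 87 (1968).
\end{thebibliography}

\end{document}
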